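\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\tC}{{\widetilde{C}}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Halphen's problem for families of curves]%
{Halphen's problem for the dimension of families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest dimension of a family of irreducible curves of degree $d$ in $\PP^3$ that lie on no surface of degree less than $s$, for all $d\ge s(s+c)$, where $c$ is an absolute constant. The extremal curves lie on rational scrolls of degree $s$. We obtain the same result in $\PP^r$ for $d\ge s(5s+2r+c)$. The main tool is a Brunn--Minkowski inequality for special linear series.
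\end{abstract}

\maketitle

\section*{Introduction}

Let $C$ be an irreducible curve of degree $d$ in the complex projective space $\PP^r$, $r\ge3$, and let $s(C)$ be the least degree of a surface containing $C$. Halphen's problem asks how large the genus of $C$ can be if $s(C)\ge s$. Here we ask on how many parameters such a curve can depend. We denote by $\Delta_r(d,s)$ the largest dimension of a family of irreducible curves of degree $d$ in $\PP^r$ with $s(C)\ge s$. The curves may be singular and of any genus. We set
\[
\delta_r(d,s)=(a+1)\Bigl(d+1-\frac{as}{2}\Bigr)+(r+1)(s+2)-8,
\qquad a=\lfloor d/s\rfloor .
\]

\begin{Main}[Exact version]\label{thm:A}
There is an absolute constant $c$ with the following property. Let $s\ge2$, and assume that
\[
r=3 \text{ and } d\ge s(s+c),
\qquad\text{or}\qquad
r\ge4 \text{ and } d\ge s(5s+2r+c).
\]
\begin{enumerate}
\item We have $\Delta_r(d,s)=\delta_r(d,s)$, and the maximum is attained by a family of smooth curves.
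\item In every family attaining the maximum, the general curve lies on a rational scroll of degree $s$.
\end{enumerate}
\end{Main}

Thus every family of dimension greater than $\delta_r(d,s)$ consists of curves on surfaces of degree less than $s$. For $r=3$, the range of Theorem~\ref{thm:A} agrees, up to a term linear in $s$, with the range $d>s(s-1)$ in which Gruson and Peskine \cite{GP} solved the problem for the genus. The two answers are of different kinds. Complete intersections have maximal genus, but they are not extremal here (Remark~\ref{rem:ci}).

Eisenbud and Harris \cite{EH} found the largest dimension of a family of nondegenerate irreducible curves in $\PP^r$. For large $d$ it is $\delta_r(d,r-1)$, and for $r=3$ this is the case $s=2$ of our problem. Lehmann \cite{Le} extended their computation of the dimension of the whole Chow variety to cycles of any dimension. For components of the Hilbert scheme of smooth space curves of genus $g$ on surfaces of degree $s$, one has, under suitable hypotheses, the upper bound
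\[
\binom{s+3}{3}-1+\max\Bigl\{\frac{d^2}{s}-g,\ \frac{d^2}{2s},\
(4-s)d+g-1+h^0(\OO_C(s-4))\Bigr\}
\]
(see \cite{Kl}). Here the surface and the curve on it are counted separately. When $d$ is comparable with $s^2$, the first term alone has the same order as $\delta_3(d,s)$. In that range one must also handle curves with $s(C)^2\ge d$, for which the surface of least degree need not be unique.

The following estimate deals with both difficulties. Its first part has no restriction on the degree.

\begin{Main}[Uniform version]\label{thm:B}
\mbox{}
\begin{enumerate}
\item Let $\Sigma$ be a family of irreducible curves of degree $d$ in $\PP^3$ whose general member $C$ has geometric genus $g$. Then
\[
\dim\Sigma\le\max\Bigl\{\frac g2,\ \frac{d^2}{2s(C)}\Bigr\}+8d .
\]
\item If $s\ge2$ and $d>s(s-1)$, then
$\dfrac{d^2}{2s}\le\Delta_3(d,s)\le\dfrac{d^2}{2s}+8d$.
\end{enumerate}
\end{Main}

Both theorems rest on an inequality for two effective line bundles $A$, $A'$ whose product is the canonical bundle of the normalization of $C$:
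\[
\Bigl(\sqrt{h^0(A)}+\sqrt{h^0(A')}\Bigr)^2\le g+2d .
\]
Clifford's theorem gives $h^0(A)+h^0(A')\le g+1$. The additional mixed term pays for the parameters of the surface. A version in rank two gives the term $g/2$ in Theorem~\ref{thm:B}.

The proof of this inequality combines Castelnuovo's method of general hyperplane sections (see \cite{ACGH}) with the passage from linear series to plane regions that is familiar from Okounkov bodies \cite{KK,LM}. Bounding a family by sections of the normal sheaf is the method of \cite{AC,EH}. Its combination with the genus bound, for curves through general points, goes back to Perrin \cite{Pe}.

\section{Notations and Conventions}
\renewcommand{\thesubsection}{(\arabic{section}.\arabic{subsection})}

We fix some terms and state the classical results that we use.

\subsection{}\label{n:bezout}
The ground field is $\CC$. Curves and surfaces are integral and projective. The normalization of a curve $C$ is $\tC$, and its genus is $g$. By B\'ezout's inequality, a curve on two distinct surfaces of degrees $\sigma$ and $\sigma'$ has degree at most $\sigma\sigma'$.

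\subsection{}\label{n:family}
A {\em family of curves} on a smooth projective variety $Y$ is an irreducible locally closed subset $\Sigma$ of the Chow variety of $Y$ whose points are curves. We freely replace $\Sigma$ by a dense open subset. So we may assume that $\Sigma$ is smooth and that the normalizations of its members form a smooth family $\cC\to\Sigma$.

For a member $f:\tC\to Y$, we denote by $N_f$ the quotient of $f^*T_Y/T_{\tC}$ by its torsion. It is a vector bundle, and $\det N_f$ is a subsheaf of $\omega_{\tC}\otimes f^*K_Y^{-1}$. The {\em characteristic map} $T_{[C]}\Sigma\to H^0(N_f)$ sends a tangent vector to its normal field.

\subsection{}
A surface $S\subset\PP^r$ is a {\em scroll of genus $\pi$} if there is a birational morphism onto $S$ from a $\PP^1$-bundle over a smooth curve of genus $\pi$ which maps the fibers to lines. If $\pi=0$, it is a {\em rational scroll}. We do not assume that $S$ is normal.

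\subsection{}\label{n:uniform}
{\em Uniform position} \cite[Chapter III, \S1]{ACGH}. Let $C\subset\PP^r$ be a curve of degree $d$. The monodromy group of a general hyperplane section $\Gamma\subset\tC$ is the full symmetric group. Hence, if $V$ is a space of sections of a line bundle on $\tC$, chosen before $\Gamma$, the rank of $V$ on a subset of $\Gamma$ depends only on the size of the subset. In particular, if $V|_\Gamma$ has dimension $n$, then any $n$ points of $\Gamma$ impose independent conditions on $V$.

\subsection{}\label{n:castelnuovo}
{\em Castelnuovo's bound} \cite[Chapter III, \S2]{ACGH}. We need only the following weak form. If the sections of a line bundle $P$ map $\tC$ birationally onto its image and $h^0(P)\ge3$, then
\[
g\le\frac{(\deg P)^2}{2(h^0(P)-2)} .
\]

\subsection{}\label{n:halphen}
{\em Halphen's bound} (\cite{GP,Ha}; see also \cite{MS} for integral curves). If $C\subset\PP^3$ has degree $d>s(s-1)$ and $s(C)\ge s$, then the arithmetic genus of $C$, and hence $g$, is at most
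\[
\frac{d^2}{2s}+\frac{d(s-4)}{2}+1 .
\]

\renewcommand{\thesubsection}{\arabic{section}.\arabic{subsection}}

\section{Special linear series on a projective curve}

This section proves the two inequalities that take the place of Clifford's theorem. We fix a curve $C\subset\PP^r$ of degree $d$ and write $\omega=\omega_{\tC}$.

\subsection{Preliminaries}

For a vector bundle $E$ on $\tC$, we set
\[
u_t(E)=h^0(E(-t))-h^0(E(-t-1)).
\]
This is the dimension of the restriction of $H^0(E(-t))$ to a hyperplane section $\Gamma$. Multiplication by a linear form without zeros on $\Gamma$ shows that $u_t(E)$ is non-increasing in $t$. Moreover, $h^0(E(-t))=\sum_{j\ge t}u_j(E)$.

We put $\kappa_t=u_t(\omega)$. Riemann--Roch gives $\kappa_{-1}=d-1$, and projection to a plane gives $2g-2\le d(d-3)$. Therefore, for $t\ge0$,
\begin{equation}\label{eq:kappa}
\kappa_t\le d-1,\qquad\text{and}\qquad \kappa_t>0\ \Longrightarrow\ t\le d-3 .
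\end{equation}

The next lemma is Castelnuovo's argument in the form that we need.

\begin{Lemma}\label{lem:product}
Let $\Gamma$ be a set of $d$ points, and let $U,U'\subset\CC^\Gamma$ be subspaces of dimensions $n,n'\ge1$. Assume that any $n$ points impose independent conditions on $U$, and that $U'$ contains a function without zeros. Then the products of elements of $U$ and $U'$ span a space of dimension at least $\min\{d,n+n'-1\}$.
\end{Lemma}

\begin{proof}
Choose $I\subset\Gamma$ such that $U'\to\CC^I$ is bijective. Choose $J\subset\Gamma\setminus I$ with $\min\{n-1,d-n'\}$ elements.

For $i\in I$, take the element of $U'$ whose restriction to $I$ is the indicator function of $i$. Multiply it by an element of $U$ that vanishes on $J$ but not at $i$. For $j\in J$, multiply a function in $U'$ without zeros by an element of $U$ that vanishes on $J\setminus\{j\}$ but not at $j$. The restrictions of these products to $I\cup J$ form a triangular matrix with non-zero diagonal.
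\end{proof}

\subsection{Line bundles}

\begin{Proposition}\label{prop:BM}
Let $A$ and $A'$ be line bundles on $\tC$ with $h^0(A)>0$ and $h^0(A')>0$. Assume that there is a non-zero map $A\otimes A'\to\omega(-k)$, where $k\ge0$. Then
\[
\Bigl(\sqrt{h^0(A)}+\sqrt{h^0(A')}\Bigr)^2\le h^0(\omega(-k))+2d .
\]
\end{Proposition}

\begin{proof}
Let $l$ and $l'$ be the largest integers with $u_l(A)>0$ and $u_{l'}(A')>0$. The given map is an isomorphism along a general hyperplane section. Hence \ref{n:uniform} and Lemma~\ref{lem:product} give
\[
\kappa_{k+i+j}\ge\min\{d,\ u_i(A)+u_j(A')-1\}
\qquad(0\le i\le l,\ 0\le j\le l').
\]
By \eqref{eq:kappa}, it follows that $u_i(A)+u_j(A')\le\kappa_{k+i+j}+1$ and that $l+l'\le d-3$.

Consider the plane regions
\[
P=\bigcup_{i=0}^{l}[i,i+1]\times[0,u_i(A)],\qquad
P'=\bigcup_{j=0}^{l'}[j,j+1]\times[0,u_j(A')].
\]
Their areas are $h^0(A)$ and $h^0(A')$, and
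\[
P+P'\subset\bigcup_{t=0}^{l+l'}[t,t+2]\times[0,\kappa_{k+t}+1].
\]
The heights of these rectangles do not increase with $t$. So the area of $P+P'$ is at most
\[
(\kappa_k+1)+\sum_{t=0}^{l+l'}(\kappa_{k+t}+1)\le h^0(\omega(-k))+2d .
\]
The assertion now follows from the Brunn--Minkowski inequality for compact subsets of the plane.
\end{proof}

\subsection{Bundles of rank two}

\begin{Proposition}\label{prop:rank2}
Let $E$ be a bundle of rank two on $\tC$ with a non-zero map $\det E\to\omega$. Let $n$ be an integer such that $h^0(E)\ge2n$ and $h^0(Q)\ge n$ for every quotient line bundle $Q$ of $E$. Then $4n\le g+6d$.
\end{Proposition}

\begin{proof}
We may assume that $n>0$. Set $\varphi_j=h^0(E(-j))$, and let $\lambda_j$ be the maximum of $h^0(L(-j))$ over all line subbundles $L\subset E$. Let $t\ge0$ be the least integer with $2\lambda_t\ge\varphi_t$. It exists because $\varphi_j=0$ for large $j$.

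If $t=0$, there is an $L$ with $h^0(L)\ge n$. Proposition~\ref{prop:BM}, applied to $L$ and $E/L$, gives $4n\le g+2d$. So we assume that $t>0$.

\medskip
{\bf Step 1:} We estimate $\varphi_0-\varphi_t$. Let $0\le j<t$. Then $2\lambda_j<\varphi_j$, so the sections of $E(-j)$ do not all lie in one line subbundle. Take a non-zero section $v$ of $E(-j)$, and let $L(-j)$ be the line subbundle containing it.

For a general hyperplane section $\Gamma$, consider the map
\[
H^0(E(-j))|_\Gamma\longrightarrow (E/L)(-j)|_\Gamma .
\]
Let $U$ be its image and $U'$ its kernel. The space $U$ is the restriction of a non-zero space of sections of a line bundle, so \ref{n:uniform} applies to it. The space $U'$ contains $v|_\Gamma$, which has no zeros. A product of elements of $U'$ and $U$ is the restriction of the exterior product of two sections of $E(-j)$, and hence comes from $H^0(\omega(-2j))$. Thus Lemma~\ref{lem:product} and \eqref{eq:kappa} yield
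\begin{equation}\label{eq:uj}
2\le u_j(E)=\dim U+\dim U'\le\kappa_{2j}+1\le d .
\end{equation}
In particular $\kappa_{2t-2}>0$, so $2t\le d$. Using $\kappa_{2j}\le\kappa_{2j-1}$, we obtain
\begin{equation}\label{eq:low}
2(\varphi_0-\varphi_t)=2\sum_{j=0}^{t-1}u_j(E)
\le\kappa_0+\sum_{i=0}^{2t-2}\kappa_i+2t
\le g-h^0(\omega(-2t))+2d .
\end{equation}

\medskip
{\bf Step 2:} We claim that
\begin{equation}\label{eq:high}
2\varphi_t\le h^0(\omega(-2t))+4d .
\end{equation}
We may assume that $\varphi_t>d$. Choose $L$ with $h^0(L(-t))=\lambda_t\ge\varphi_t/2$. By the minimality of $t$ and \eqref{eq:uj},
\[
2\lambda_t\le2\lambda_{t-1}<\varphi_{t-1}\le\varphi_t+d .
\]
Hence $h^0((E/L)(-t))\ge\varphi_t-\lambda_t>(\varphi_t-d)/2$. We apply Proposition~\ref{prop:BM} to $L(-t)$ and $(E/L)(-t)$ with $k=2t$. It gives $2(\varphi_t-d)\le h^0(\omega(-2t))+2d$, which is \eqref{eq:high}.

Adding \eqref{eq:low} and \eqref{eq:high}, we find $4n\le2\varphi_0\le g+6d$.
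\end{proof}

\section{Families of space curves}

We divide families of space curves into two classes. In the first, the curves pass through as many general points as the dimension allows, and Proposition~\ref{prop:rank2} applies. In the second, each curve moves on a surface that it determines, and Proposition~\ref{prop:BM} applies.

\subsection{Preliminaries}

Let $\Sigma$ be a family of curves on a smooth projective variety $Y$. Let $\cC_k$ be the $k$-fold fiber product of $\cC$ over $\Sigma$, and let $\ev_k:\cC_k\to Y^k$ be the evaluation map. For a member $C$, we set $W=T_{[C]}\Sigma$. For $Z=p_1+\cdots+p_k$ with $p_i\in\tC$, we denote by $W(-Z)$ the subspace of vectors whose normal field vanishes at all $p_i$.

The second part of the following lemma is due to Arbarello and Cornalba \cite{AC}.

\begin{Lemma}\label{lem:char}
\mbox{}
\begin{enumerate}
\item At a general point $(C,p_1,\ldots,p_k)$ of $\cC_k$, the fiber of $\ev_k$ is smooth, and its tangent space maps isomorphically onto $W(-Z)$.
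\item For general $C$, the characteristic map is injective. In particular, $\dim\Sigma\le h^0(N_f)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The map $f$ is an immersion at each $p_i$. So a vector of $W$ lifts to the kernel of the differential of $\ev_k$ exactly when its normal field vanishes at all $p_i$, and then the lift is unique. Generic smoothness gives the rest.

(2) Let $d$ be the degree of the curves in some embedding of $Y$, and take $k>d^2$. No other member contains $k$ distinct points of $C$, so the general fiber of $\ev_k$ is finite. Hence $W(-Z)=0$. This space contains the kernel of the characteristic map.
\end{proof}

\subsection{The surface attached to a general member}

In the rest of this section, $\Sigma$ is a family of curves of degree $d$ in $\PP^3$. We put $D=\dim\Sigma$ and $N=N_f$ for a general member. Let $m\ge0$ be the largest integer such that
\[
W\longrightarrow N|_{p_1}\oplus\cdots\oplus N|_{p_m}
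\]
is surjective at a general point of $\cC_m$. Then
\begin{equation}\label{eq:m}
h^0(N)\ge2m,\qquad\text{and}\qquad h^0(Q)\ge m
\end{equation}
for every line bundle $Q$ that receives a non-zero map from $N$.

\begin{Proposition}\label{prop:dichotomy}
\mbox{}
\begin{enumerate}
\item If $D\le2m+1$, then $D\le g/2+8d$.
\item If $D\ge2m+2$, there is a dominant rational map $C\mapsto S_C$ from $\Sigma$ to an irreducible variety $\cS$ of surfaces in $\PP^3$ such that $C\subset S_C$ and $\dim\cS\le m$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) We have $\det N\subset\omega(4)$. By \eqref{eq:m}, the bundle $N(-2)$ satisfies the hypotheses of Proposition~\ref{prop:rank2} with $n=m-2d$. Hence $4m\le g+14d$, and $D\le g/2+7d+1$.

(2) For $k\in\{m,m+1\}$ and general $z\in\cC_k$, let $\Phi(z)$ be the component through $z$ of the fiber of $\ev_k$. Let $S(z)$ be the closure of the union of the curves parametrized by $\Phi(z)$. It is irreducible.

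For general $Z$ of degree $m$, the space $W(-Z)$ has dimension $D-2m\ge2$. By the maximality of $m$, its values at a general point of $\tC$ span a line. Lemma~\ref{lem:char} therefore shows that $\dim\Phi(z)\ge1$ for both values of $k$, so $\dim S(z)\ge2$. For $k=m$, it also shows that the map from the total space over $\Phi(z)$ to $\PP^3$ has generic rank two. Thus $S(z)$ is a surface in that case.

Now take a general $z'\in\cC_{m+1}$, and let $z\in\cC_m$ be obtained by forgetting any one of its points. Then $\Phi(z')$ maps into $\Phi(z)$, and so $S(z')=S(z)$. It follows that $S(z')$ is independent of each of the points. Hence it depends only on $C$, and we call it $S_C$. This defines the rational map, and $\cS$ is the closure of its image.

Let $W_0\subset W$ be the tangent space to the fiber of this map at a general $C$. The curves of that fiber lie on $S_C$ and sweep it out. So $W_0$ consists of sections of a line subbundle of $N$. The map $C\mapsto S_C$ is constant along $\Phi(z)$, which gives
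\[
W_0(-Z)\supset W(-Z)\ne0
\]
for general $Z$ of degree $m$. General points impose independent conditions on a space of sections of a line bundle as long as a non-zero section remains. Therefore $\dim W_0=m+\dim W_0(-Z)\ge D-m$, that is, $\dim\cS\le m$.
\end{proof}

\subsection{Upper estimate of the dimension}\label{sub:upper}

Assume that $D\ge2m+2$. Let $S$ be a general member of $\cS$, and let $\sigma$ be its degree. Let $X$ be the minimal resolution of the normalization of $S$, and let $H$ be the pull-back to $X$ of the hyperplane class.

Take a general curve $C$ in the fiber over $S$, and denote its strict transform on $X$ also by $C$. These curves sweep out $X$. So $C$ is nef, and $X\to\PP^3$ is an immersion at a general point of $C$. Let $A'$ be the pull-back of $K_X$ to $\tC$, and put
\[
A=\omega\otimes A'^{-1},\quad \alpha=h^0(A),\quad \beta=h^0(A'),\quad
\gamma=\min\{\alpha,\beta\},\quad y=K_X\cdot C .
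\]
Riemann--Roch, the adjunction formula and the Hodge index theorem give
\begin{equation}\label{eq:basic}
\alpha-\beta=g-1-y,\qquad 2g-2\le C^2+y,\qquad C^2\le d^2/\sigma .
\end{equation}

\begin{Proposition}\label{prop:surface}
With this notation, the following hold.
\begin{enumerate}
\item $D\le\alpha+\dim\cS\le\alpha+m$, and $m\le\alpha$.
\item $h^0(A'(3))>0$, $y\ge-3d$, and $m\le h^0(A'(4))\le\beta+4d$.
\item $2\alpha+2\sqrt{\alpha\beta}\le C^2+3d$.
\item $D\le\alpha+\gamma+4d\le\dfrac{d^2}{2\sigma}+\dfrac{11}{2}d$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) The fiber over $S$ gives a family of curves on $X$ of dimension $D-\dim\cS$. By Lemma~\ref{lem:char} and \ref{n:family}, this dimension is at most $\alpha$. Since $\dim\cS\le m$ and $D\ge2m$, both assertions follow.

(2) Exterior multiplication with $\bigwedge^2T_X$ defines a non-zero map $N\to A'(4)$. The bundle $N(-1)$ is globally generated, so $A'(3)$ has a non-zero section. Hence $y\ge-3d$. The last assertion follows from \eqref{eq:m}.

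(3) If $\beta=0$, then \eqref{eq:basic} gives $2\alpha\le C^2-y\le C^2+3d$. If $\beta>0$, Proposition~\ref{prop:BM} gives $\alpha+\beta+2\sqrt{\alpha\beta}\le g+2d$. Adding $\alpha-\beta=g-1-y$, we find
\[
2\alpha+2\sqrt{\alpha\beta}\le2g-1-y+2d\le C^2+2d+1 .
\]

(4) By (1) and (2), we have $m\le\gamma+4d$. Now use $\gamma\le\sqrt{\alpha\beta}$, part (3) and \eqref{eq:basic}.
\end{proof}

Since $\sigma\ge s(C)$, Propositions \ref{prop:dichotomy} and \ref{prop:surface} prove Theorem~\ref{thm:B}(1).

\section{The maximal dimension}

We first construct large families on rational scrolls. We then show that they are the largest ones, in $\PP^3$ and afterwards in $\PP^r$.

\subsection{Curves on rational scrolls}

For fixed $d$, we set
\[
q_s(a)=(a+1)(d+1-as/2).
\]
This concave quadratic function has its maximum at $(d+1)/s-1/2$. The integer $\lfloor d/s\rfloor$ is within $1/2$ of that point. So it maximizes $q_s$ on $\ZZ$, and
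\begin{equation}\label{eq:q}
q_s(\lfloor d/s\rfloor)\ge q_s\Bigl(\frac{d+1}{s}\Bigr)
=\frac{(d+1)(d+1+s)}{2s}\ge\frac{d^2}{2s}+\frac d2+\frac ds .
\end{equation}
If $s<\sigma\le d/3$ and $a=\lfloor d/\sigma\rfloor$, then
\begin{equation}\label{eq:mono}
\delta_3(d,s)\ge q_s(a)+4s
=\delta_3(d,\sigma)+(\sigma-s)\Bigl(\frac{a(a+1)}{2}-4\Bigr)>\delta_3(d,\sigma).
\end{equation}

\begin{Proposition}\label{prop:exist}
Let $r\ge3$ and $s\ge2$. If $d>s(s-1)$, then $\Delta_r(d,s)\ge d^2/(2s)$. If $d>s^2$, there is a family of smooth curves of degree $d$ in $\PP^r$ with $s(C)=s$ that has dimension $\delta_r(d,s)$.
\end{Proposition}

\begin{proof}
Let $X=\PP(\OO(\lfloor s/2\rfloor)\oplus\OO(\lceil s/2\rceil))$ over $\PP^1$, with tautological class $H$ and fiber $F$. Then $H$ is very ample, $H^2=s$, $h^0(H)=s+2$ and $\dim\operatorname{Aut}X=6$.

A general choice of $r+1$ sections of $H$ defines a finite birational morphism $\nu$ from $X$ onto a surface $S\subset\PP^r$ of degree $s$. Since $\nu$ is the normalization, $S$ determines $\nu$ up to an automorphism of $X$. So these surfaces depend on $(r+1)(s+2)-7$ parameters.

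Write $d=as+b$ with $0\le b<s$. The linear system $|aH+bF|$ is very ample, of dimension $q_s(a)-1$. The map $\nu$ is an immersion outside a finite set, and the pairs of distinct points that it identifies form a set of dimension at most one. A general member of $|aH+bF|$ avoids the finite set and contains no such pair. Its image is therefore a smooth curve $C$ of degree $d$.

If $d>s(s-1)$, then $s(C)=s$ by \ref{n:bezout}, and the first assertion follows from \eqref{eq:q}. If $d>s^2$, then $C$ determines $S$. Letting $S$ vary, we obtain a family of dimension
\[
q_s(a)-1+(r+1)(s+2)-7=\delta_r(d,s). \qedhere
\]
\end{proof}

For $d>s(s-1)$ and $s(C)\ge s$, Halphen's bound gives $g\le d^2/s$. So Theorem~\ref{thm:B}(2) follows from Theorem~\ref{thm:B}(1) and Proposition~\ref{prop:exist}.

\subsection{The case of $\PP^3$}

\begin{Theorem}\label{thm:P3}
There is an absolute constant $c>32$ with the following property. Let $s\ge2$ and $d\ge s(s+c)$. Let $\Sigma$ be a family of curves of degree $d$ in $\PP^3$ with $s(C)\ge s$ and $D=\dim\Sigma\ge\delta_3(d,s)$. Then $D=\delta_3(d,s)$, and the general member lies on a rational scroll of degree $s$.
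\end{Theorem}

\begin{proof}
The constants implied by the symbol $O$ below are absolute and do not depend on $c$. We take $c$ large compared with all of them.

\medskip
{\bf Step 1:} We find the surface. By \eqref{eq:q} and \ref{n:halphen},
\begin{equation}\label{eq:large}
D-\frac g2\ge\frac d4\Bigl(\frac ds-s\Bigr)\ge\frac{cd}{4}>8d .
\end{equation}
Hence $D\ge2m+2$ by Proposition~\ref{prop:dichotomy}, and we may use the notation of \S\ref{sub:upper}. We have $\sigma\ge s$, and we put $e=d/\sigma$.

Comparing \eqref{eq:q} with Proposition~\ref{prop:surface}(4), we find $e\ge d/s-10$. In particular $e\ge d/(2s)$, that is, $\sigma\le2s$. Therefore
\begin{equation}\label{eq:e}
e\ge c-10,\qquad \sigma\le4e .
\end{equation}
By \eqref{eq:q} and \eqref{eq:mono},
\begin{equation}\label{eq:D}
D\ge\delta_3(d,\sigma)\ge\frac{de+d}{2}+e ,
\end{equation}
and the first inequality is strict if $\sigma>s$.

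\medskip
{\bf Step 2:} We show that $\beta$ and $m$ are $O(\sigma)$. Proposition~\ref{prop:surface} and \eqref{eq:D} give $\alpha\ge D/2\ge de/4$, together with
\[
\alpha+\sqrt{\alpha\gamma}\le\frac{de+3d}{2},\qquad
\alpha+\gamma+4d\ge\frac{de+d}{2}.
\]
Subtracting, we obtain
\begin{equation}\label{eq:gamma}
\sqrt\gamma\,(\sqrt\alpha-\sqrt\gamma)\le5d .
\end{equation}

Suppose that $\gamma>\alpha/4$. Then $(\sqrt\alpha-\sqrt\gamma)^2\le25d^2/\gamma\le400d/e\le d$. By Propositions \ref{prop:surface}(4) and \ref{prop:BM},
\[
2D\le(\sqrt\alpha+\sqrt\gamma)^2+(\sqrt\alpha-\sqrt\gamma)^2+8d\le g+11d .
\]
This contradicts \eqref{eq:large}. So $\gamma=\beta\le\alpha/4$, and \eqref{eq:gamma} gives $\beta\le5d$.

By \eqref{eq:basic} and Proposition~\ref{prop:surface}(1),
\begin{equation}\label{eq:key}
D\le\frac{C^2-y}{2}+\beta+\dim\cS,\qquad \dim\cS\le m .
\end{equation}
Since $m\le\beta+4d$ and $C^2\le de$, it follows from \eqref{eq:D} that $y\le27d$. Thus $\deg A'(4)\le31d$. Moreover,
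\[
g=\alpha-\beta+1+y\ge de/4-8d\ge de/8 .
\]
As $A'(3)$ is effective, the sections of $A'(4)$ map $\tC$ birationally. Castelnuovo's bound \ref{n:castelnuovo} now gives
\[
h^0(A'(4))\le2+\frac{(31d)^2}{2g}=O(\sigma).
\]
Both $\beta$ and $m$ are at most $h^0(A'(4))$.

Substituting this in \eqref{eq:key} and using \eqref{eq:D} again, we find
\[
(de-C^2)+(y+d)\le O(\sigma).
\]
The first bracket is non-negative, and the second is at least $-2d$. Since $\sigma=d/e$ and $e$ is large, we conclude that
\begin{equation}\label{eq:fine}
y+d\le O(\sigma),\qquad y<0,\qquad \beta=0,\qquad C^2\ge de/2 .
\end{equation}

\medskip
{\bf Step 3:} We show that $M=K_X+H$ is not nef. Suppose that it is. Then $y+d=M\cdot C\ge0$. So \eqref{eq:D} and \eqref{eq:key} give $e\le\dim\cS\le m=O(\sigma)$.

Decompose the nef classes $M$ and $H$ along $C$ and its orthogonal complement. The complement is negative definite, so the Cauchy--Schwarz inequality gives
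\[
(M\cdot H)\,C^2\le2\,(M\cdot C)(H\cdot C).
\]
By \eqref{eq:fine} and \eqref{eq:e}, we get $M\cdot H=O(\sigma/e)=O(1)$.

Since $C$ is nef and $K_X\cdot C<0$, the surface $X$ has Kodaira dimension $-\infty$. Hence $K_X^2\le9$, and
\[
0\le M^2=K_X^2+2M\cdot H-\sigma
\]
shows that $\sigma=O(1)$. Then $e=O(1)$, which contradicts \eqref{eq:e}.

\medskip
{\bf Step 4:} We identify $X$. As $H$ is nef, the cone theorem provides a $K_X$-negative extremal ray on which $M$ is negative. Such a ray is spanned by a $(-1)$-curve, by a line in $X=\PP^2$, or by a fiber of a $\PP^1$-bundle structure on $X$ \cite[Theorems 1.24 and 1.28]{KM}. By the minimality of the resolution, $H$ has positive degree on every $(-1)$-curve. So the first case does not occur.

Suppose that $X=\PP^2$. Since $\sigma\ge2$, we have $H=\OO(2)$, $\sigma=4$ and $d=2k$ for some $k$. Such surfaces depend on at most $24-9=15$ parameters. As $S$ is general in $\cS$, \eqref{eq:key} gives $D\le k(k+3)/2+15$. But $\delta_3(2k,4)=k(k+3)/2+17$, contrary to \eqref{eq:D}.

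Hence $X$ is a $\PP^1$-bundle over a curve $B$ of some genus $\pi$, and its fiber $F$ satisfies $H\cdot F=1$. Thus $S$ is a scroll of genus $\pi$.

\medskip
{\bf Step 5:} We count parameters on the scroll. Put $a=C\cdot F$. Numerically,
\[
C\equiv aH+(d-a\sigma)F,\qquad K_X\equiv-2H+(\sigma+2\pi-2)F .
\]
Hence
\[
C^2=2ad-a^2\sigma,\qquad \frac{C^2-y}{2}=q_\sigma(a)-1-a\pi .
\]
In particular, \eqref{eq:fine} gives $a\ge e/4>2$.

The rulings define a morphism $\phi$ from $B$ to the Grassmannian of lines in $\PP^3$. It is birational onto a curve of Pl\"ucker degree $\sigma$, and that curve determines $S$. For any curve of this degree and genus in the Grassmannian, $N_\phi$ is a globally generated bundle of rank $3$ and degree at most $4\sigma+2\pi-2$. Three general sections span a trivial subsheaf of colength $\deg N_\phi$, so
\[
h^0(N_\phi)\le4\sigma+2\pi+1 .
\]
By Lemma~\ref{lem:char}, this number bounds the dimension of every family of such curves. It therefore bounds $\dim\cS$.

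Now \eqref{eq:key}, with $\beta=0$, becomes
\[
D\le q_\sigma(a)+4\sigma-(a-2)\pi\le\delta_3(d,\sigma)-(a-2)\pi .
\]
Comparing with \eqref{eq:D}, we conclude that $\pi=0$, $\sigma=s$ and $D=\delta_3(d,s)$.
\end{proof}

\subsection{The case of $\PP^r$}

We reduce to $\PP^3$ by projection. For this we need to know that a general projection does not create a surface of small degree. As in proofs of Laudal's lemma on plane sections \cite{La}, we differentiate the equation with respect to the auxiliary parameters.

\begin{Lemma}\label{lem:lift}
Let $C\subset\PP^r$ be a curve of degree $d$, where $r\ge4$. Assume that a general projection $C'\subset\PP^3$ satisfies $s(C')=\sigma$ and that $d>\sigma(3\sigma-2)$. Then $C$ lies on a surface of degree $\sigma$.
\end{Lemma}

\begin{proof}
Let $V=H^0(\PP^r,\OO(1))$. For $x=(x_0,\ldots,x_3)$ in a dense open set $\Omega\subset V^4$, the projection $\rho_x$ maps $C$ birationally onto a curve $C'_x$ of degree $d$. After shrinking $\Omega$, we can choose non-zero forms $F_x(T_0,\ldots,T_3)$ of degree $\sigma$ that vanish on $C'_x$ and depend regularly on $x$.

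By the minimality of $\sigma$, the form $F_x$ is irreducible, and one of its partial derivatives does not vanish on $C'_x$. We may assume that this is $F'_x=\partial F_x/\partial T_0$ for all $x\in\Omega$. We may also fix $z_4,\ldots,z_r\in V$ that complete every $x\in\Omega$ to a basis of $V$.

Define forms on $\PP^r$, depending on $x$, by $\Psi_3(x)=F_x(x_0,\ldots,x_3)$ and
\begin{align*}
\Psi_k(x)&=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\Psi_3(x_0+\epsilon z_k,x_1,x_2,x_3)\\
&=G_{x,k}(x_0,\ldots,x_3)+z_k\,F'_x(x_0,\ldots,x_3)
\qquad(4\le k\le r).
\end{align*}
Here $G_{x,k}$ is a form of degree $\sigma$. These $r-2$ forms vanish on $C$, and so do all their derivatives with respect to $x$.

On the open set where $F'_x(x_0,\ldots,x_3)\ne0$, the forms $\Psi_k(x)$ cut out transversally a smooth surface $S_x$. It contains the generic point of $C$, and $\rho_x$ maps it isomorphically onto $\{F_x=0,\ F'_x\ne0\}$.

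Let $\dot\Psi$ be a first derivative of some $\Psi_k$ with respect to $x$. In the basis $x_0,\ldots,x_3,z_4,\ldots,z_r$, it has degree at most two in the $z_j$. On $S_x$ we have $z_j=-G_{x,j}/F'_x$. So $(F'_x)^2\dot\Psi$ agrees on $S_x$ with a form of degree $3\sigma-2$ in $x_0,\ldots,x_3$. This form vanishes on $C'_x$. Since $d>\sigma(3\sigma-2)$, it is divisible by $F_x$. Hence $\dot\Psi$ vanishes on $S_x$.

This means that the vector fields on $\Omega$, viewed on $\Omega\times\PP^r$, are tangent to the smooth variety $\bigcup_x\{x\}\times S_x$. Consequently the closure $S$ of $S_x$ does not depend on $x$. It contains $C$, and a general projection maps it finitely and birationally onto a surface of degree $\sigma$. Thus $\deg S=\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $r=3$, the theorem follows from Proposition~\ref{prop:exist} and Theorem~\ref{thm:P3}. Let $r\ge4$, and take the same constant $c$. By Proposition~\ref{prop:exist}, it suffices to consider a family $\Sigma$ with $s(C)\ge s$ and $D=\dim\Sigma\ge\delta_r(d,s)$. For its general member, write $h^0(\OO_{\tC}(1))=k+2$. Then $k\le d$.

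Under a general projection to $\PP^n$, $n\ge2$, the curve $C$ is recovered from its image and $r-n$ sections of $\OO_{\tC}(1)$. So the projected family has dimension at least $D-(r-n)(k+2)$.

We first take $n=2$ and show that $k\le s$. By Lemma~\ref{lem:char}, a family of plane curves of degree $d$ and genus $g$ has dimension at most $h^0(\omega(3))=3d+g-1$. With \ref{n:castelnuovo}, this gives
\[
D\le\theta(k):=\frac{d^2}{2k}+3d+(r-2)(k+2)-1 .
\]
Our hypothesis implies $d\ge5s(s+1)$ and $d\ge2(r+1)s$. Hence \eqref{eq:q} yields
\begin{align*}
\delta_r(d,s)-\theta(s+1)&\ge\frac{d^2}{2s(s+1)}-\frac{5d}{2}+\frac ds+3s-r+1>0,\\
\delta_r(d,s)-\theta(d)&\ge\frac{d^2}{2s}-(r+1)d+2r+1>0 .
\end{align*}
Since $\theta$ is convex, $k$ cannot lie between $s+1$ and $d$. So $k\le s$.

Now take $n=3$, and let $\Sigma'$ be the projected family. Since $d>3s^2$, Lemma~\ref{lem:lift} shows that its general member $C'$ has $s(C')\ge s$. Moreover,
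\[
\dim\Sigma'\ge D-(r-3)(k+2)\ge\delta_r(d,s)-(r-3)(s+2)=\delta_3(d,s).
\]
By Theorem~\ref{thm:P3}, equality holds throughout. Thus $D=\delta_r(d,s)$ and $k=s$. Also, $C'$ lies on a rational scroll of degree $s$, and as in \S\ref{sub:upper} it lifts to the corresponding $\PP^1$-bundle $X$.

The restriction map $H^0(X,H)\to H^0(\OO_{\tC}(1))$ is injective because $d>s$. Both spaces have dimension $s+2$, so all coordinates of $\PP^r$ extend to $X$. They map $X$ birationally onto a rational scroll of degree $s$ that contains $C$.
\end{proof}

\subsection{Remarks}

\begin{Remark}\label{rem:ci}
For $d=st$ with $t>s$, the complete intersections of type $(s,t)$ in $\PP^3$ have maximal genus. They form a family of dimension
\[
\binom{s+3}{3}+\binom{t+3}{3}-\binom{t-s+3}{3}-2
=\frac{d^2}{2s}-\frac{sd}{2}+\frac{s^3}{3}+O(d).
\]
When $s\to\infty$ and $t/s\to1$, this is asymptotically two thirds of $\Delta_3(d,s)$.
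\end{Remark}

\begin{Remark}
The condition $s(C)\ge s$ is open. In the range of Theorem~\ref{thm:A}, the families of Proposition~\ref{prop:exist} are therefore dense in irreducible components of the Chow variety.
\end{Remark}

\begin{Remark}
The constant $c$ is effective, but the proof gives a large value. For $s(s-1)<d<s(s+c)$, our results determine $\Delta_3(d,s)$ only up to the error $8d$ of Theorem~\ref{thm:B}(2). For $d\le s(s-1)$ they give the upper bound of Theorem~\ref{thm:B}(1), and we do not know the exact value.
\end{Remark}

\end{document}
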